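# Pólya's conjecture on arbitrary domains: high dimensions, the exponent one half, and a ten percent bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pólya conjectured that the Weyl term bounds the Dirichlet counting function from above and the Neumann counting function from below. We prove three results that need no assumption on the shape or topology of the domain. First, both inequalities hold up to a factor that tends to 1 as the dimension grows, uniformly in the domain and the energy. Second, the sharp semiclassical inequality for Neumann Riesz means holds for every order $\gamma\ge1/2$. This proves the Neumann conjecture for all cylinders. Third, in every dimension, every Dirichlet eigenvalue is at least $0.9$ times its conjectured bound, and every Neumann eigenvalue is at most $1.22$ times its conjectured bound. We also find the optimal constant in the three-dimensional Pólya inequality with a constant magnetic field.

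## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded and open. Let $\lambda_1\le\lambda_2\le\cdots$ be its Dirichlet eigenvalues and $0=\mu_1\le\mu_2\le\cdots$ its Neumann eigenvalues. In Neumann statements we assume that $H^1(\Omega)\subset L^2(\Omega)$ is compact, as it is for Lipschitz domains. Put
$$N_D(\lambda)=\#\{j:\lambda_j<\lambda\},\qquad N_N(\lambda)=\#\{j:\mu_j<\lambda\},\qquad W(\lambda)=\frac{\omega_d|\Omega|}{(2\pi)^d}\lambda^{d/2},$$
where $\omega_d$ is the volume of the unit ball. Define $w_k$ by $W(w_k)=k$.

Rohleder's comparison of curl curl and Dirichlet eigenvalues [1] is motivated by the question of how the Dirichlet and Neumann spectra are ordered on an arbitrary domain. Friedlander [2] proved $\mu_{k+1}\le\lambda_k$. The central conjecture of the subject, due to Pólya, says that the Weyl term always separates the two spectra:
$$\mu_{k+1}\le w_k\le\lambda_k,\qquad\text{equivalently}\qquad N_D\le W\le N_N. \tag{1}$$

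### Previous results

Conjecture (1) is known for tiling domains [3, 4] and balls [5, 6]. It is also known for products in which a factor of dimension at least two satisfies it [7], for thin products [8], and for some other special shapes. Tang and Wang recently proved the Dirichlet inequality for simply connected planar domains [9], and the Neumann counterpart is [10].

For arbitrary domains, the classical bounds of Berezin [11], Li and Yau [12] and Kröger [13] give
$$N_D\le\Big(1+\frac2d\Big)^{d/2}W,\qquad N_N\ge\frac2{d+2}\,W. \tag{2}$$
As $d\to\infty$, these constants tend to $e$ and $0$. Recent papers [14] improve the Dirichlet coefficient by refining the Fourier argument of Li and Yau.

The bounds (2) come from sharp inequalities for Riesz means of order $\gamma\ge1$; see [7]. Conjecture (1) is the case $\gamma=0$. Frank and Larson [15] proved that on convex domains the sharp inequalities persist for some $\gamma<1$. To my knowledge, no order below 1 was known for arbitrary domains in any dimension $d\ge2$.

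### New results

**Theorem 1 (Pólya's conjecture holds asymptotically in the dimension).** There is an absolute constant $C$ such that, for all $d\ge3$, all $\Omega$ and all $\lambda>0$,
$$N_D(\lambda)\le(1+Cd^{-1/12})\,W(\lambda),\qquad N_N(\lambda)\ge(1-Cd^{-1/12})\,W(\lambda).$$

**Theorem 2 (the sharp Neumann inequality down to order one half).** For all $d\ge2$, all $\Omega$, all $\lambda>0$ and all $\gamma\ge\frac12$,
$$\sum_j(\lambda-\mu_j)_+^\gamma\ \ge\ \frac{|\Omega|}{(2\pi)^d}\int_{\mathbb R^d}(\lambda-|p|^2)_+^\gamma\,dp. \tag{3}$$
Consequently, every cylinder $\Omega\times(0,L)$ satisfies the Neumann half of Pólya's conjecture.

The constant in (3) is optimal, by Weyl's law. For the next theorem, put
$$a_d=\frac{4\,\omega_{d-1}}{(d+1)\,\omega_d},\qquad A_d=\frac{\sqrt d}{2}\Big(1+\frac1d\Big)^{(d+1)/2}a_d .$$
Thus $a_2=8/(3\pi)$, $A_2=2\sqrt3/\pi$, $a_3=3/4$ and $A_3=2/\sqrt3$.

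**Theorem 3 (explicit bounds).** For all $d\ge2$ and all $\Omega$, we have $N_D\le A_dW$ and $N_N\ge a_dW$. In particular, for all $k\geq1$,
$$\lambda_k\ge0.9\,w_k,\qquad \mu_{k+1}\le1.22\,w_k .$$

The table compares Theorem 3 with (2). It omits the refined constants of [14], which I have not recomputed.

| $d$ | $\lambda_k/w_k\ge$ (Li–Yau) | Theorem 3 | $\mu_{k+1}/w_k\le$ (Kröger) | Theorem 3 |
|---|---|---|---|---|
| 2 | 0.500 | 0.906 | 2.000 | 1.179 |
| 3 | 0.600 | 0.908 | 1.843 | 1.212 |
| 4 | 0.666 | 0.918 | 1.733 | 1.214 |
| 5 | 0.714 | 0.927 | 1.651 | 1.207 |

The Li–Yau bound remains true with a constant magnetic field [16]. Frank, Loss and Weidl [17] showed that Pólya's inequality does not, and that the optimal factor in the plane is 2. Our proof gives the optimal factor in space.

**Theorem 4.** Let $N_{D,b}$ be the Dirichlet counting function on $\Omega\subset\mathbb R^3$ with a constant magnetic field of strength $b>0$. Then $N_{D,b}\le\frac2{\sqrt3}W$. No smaller constant works for all $\Omega$ and $\lambda$.

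This paper does not prove (1) in full, the Dirichlet analogue of (3) for $\gamma<1$, or the conjecture $\mu_{k+d}\le\lambda_k$ discussed in [1].

### Method

For Theorems 2–4 we treat one coordinate as time and encode the slices of $\Omega$ in the coefficients of a matrix differential equation. The eigenvalues of that equation are controlled by the integral of a trace, which is proportional to $|\Omega|$. For Theorem 1 we use two coordinates. In high dimension they can be chosen so that the coefficients vary slowly.

Reduction to matrix-valued problems is an idea of Laptev and Weidl [18]. Counting unitary eigenphases by an exact trace identity is also the mechanism in [9], where the transport runs around a planar boundary curve. Plane waves as Neumann trial functions go back to [13].

The *index* of a Hermitian form is the largest dimension of a subspace on which it is negative definite. By the min–max principle, $N_D(\lambda)$ and $N_N(\lambda)$ are the indices of $\int_\Omega(|\nabla u|^2-\lambda|u|^2)$ on $C_c^\infty(\Omega)$ and on $H^1(\Omega)$, respectively.

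## 2. Three one-dimensional lemmas

In this section $B$ and $Q$ are bounded measurable functions on $[0,T]$ with values in the Hermitian $n\times n$ matrices. No sign is assumed for $Q$. The first two lemmas use classical matrix oscillation arguments, as in [19].

**Lemma 5.** Suppose $B\ge\varepsilon I$ for some $\varepsilon>0$. Then the index of
$$\int_0^T\big(\langle\psi',B^{-1}\psi'\rangle-\langle\psi,B\psi\rangle\big)\,dt$$
on $H_0^1((0,T);\mathbb C^n)$ is at most $\frac1\pi\int_0^T\operatorname{tr}B\,dt$.

*Proof.* Give $L^2((0,T);\mathbb C^n)$ the norm $\|\psi\|_B^2=\int\langle\psi,B\psi\rangle$. Let $D_\theta=-iB^{-1}\frac d{dt}$, defined on the $H^1$ functions with $\psi(T)=e^{i\theta}\psi(0)$. This operator is self-adjoint and has compact resolvent. Its domain contains $H_0^1$, where our form equals $\|D_\theta\psi\|_B^2-\|\psi\|_B^2$. Hence, for every $\theta$, the index is at most the number $\nu(\theta)$ of eigenvalues of $D_\theta$ in $(-1,1)$.

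Let $\partial_tU=isBU$ with $U(0,s)=I$. For real $s$ the matrix $U$ is unitary. The multiplicity of $s$ as an eigenvalue of $D_\theta$ is $\dim\ker(U(T,s)-e^{i\theta})$. Since $\partial_t(U^*\partial_sU)=iU^*BU$,
$$-iU(T,s)^*\partial_sU(T,s)=\int_0^TU^*BU\,dt>0 .$$

By analytic perturbation theory for normal matrices, the eigenvalues of $U(T,s)$ can be written $e^{i\theta_j(s)}$ with $\theta_j$ real analytic. The last identity gives $\theta_j'>0$ and $\sum_j\theta_j'=\int\operatorname{tr}B$. Therefore
$$\frac1{2\pi}\int_0^{2\pi}\nu(\theta)\,d\theta=\sum_j\frac{\theta_j(1)-\theta_j(-1)}{2\pi}=\frac1\pi\int_0^T\operatorname{tr}B\,dt.\qquad\square$$

**Lemma 6.** Suppose $Q\le I$. Then the index of $\int_0^T(|\psi'|^2-\langle\psi,Q\psi\rangle)\,dt$ on $H^1((0,T);\mathbb C^n)$ is at least $\frac1\pi\int_0^T\operatorname{tr}Q\,dt$.

*Proof.* For $z\in[0,2]$, let $\Phi''=(z-Q)\Phi$ with $\Phi(0)=I$ and $\Phi'(0)=0$. Then
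$$\Phi^*\Phi'(t)=\int_0^t\big(\Phi'^*\Phi'+\Phi^*(z-Q)\Phi\big) \tag{4}$$
is Hermitian. So the matrices $Z_\pm=\Phi\pm i\Phi'$ satisfy $Z_\pm^*Z_\pm=G$, where $G=\Phi^*\Phi+\Phi'^*\Phi'>0$. Thus $S(t,z)=Z_-Z_+^{-1}$ is unitary. Put
$$E=\Phi Z_+^{-1}=\frac{I+S}2,\qquad F=\Phi'Z_+^{-1}=\frac{I-S}{2i}.$$
Then $EE^*+FF^*=I$ and $E^*F=-\frac12\operatorname{Im}S$. Moreover, $\dim\ker(S(T,z)-I)$ is the multiplicity of $-z$ as a Neumann eigenvalue of $-d^2/dt^2-Q$.

Let $\vartheta(t,z)$ be the continuous argument of $\det S$ with $\vartheta(0,z)=0$. Differentiation gives
$$\partial_t\vartheta=-i\operatorname{tr}G^{-1}(Z_-^*Z_-'-Z_+^*Z_+')=2\operatorname{tr}\big(FF^*+(Q-z)EE^*\big).$$
At $z=0$ this equals $2\operatorname{tr}Q+2\operatorname{tr}\big((I-Q)FF^*\big)\ge2\operatorname{tr}Q$. Hence $\vartheta(T,0)\ge2\int\operatorname{tr}Q$.

At $z=2$, formula (4) shows that $\operatorname{Im}S<0$ for $t>0$. By continuity in $t$, the number $\vartheta(T,2)$ is the sum of the eigenphases of $S(T,2)$ taken in $(-\pi,0)$. Extend these to continuous eigenphases $\theta_j(z)$ of $S(T,z)$ on $[0,2]$. Then $\sum_j\theta_j(0)=\vartheta(T,0)$.

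On $(0,2)$, the function $\theta_j$ takes every value in $2\pi\mathbb Z\cap[0,\theta_j(0))$. There are at least $\theta_j(0)/2\pi$ such values. Summing over $j$ gives at least $\frac1\pi\int\operatorname{tr}Q$ negative Neumann eigenvalues, counted with multiplicity. $\square$

The third lemma is the known reverse Lieb–Thirring inequality. The scalar case is due to Glaser, Grosse and Martin and to Schmincke [20]. The matrix case follows from the trace formulas in [18]. We include a proof.

**Lemma 7.** Extend $Q$ by zero. Let $-s_j^2$, with $s_j>0$, be the negative eigenvalues of $-d^2/dt^2-Q$ in $L^2(\mathbb R;\mathbb C^n)$, repeated with multiplicity. Then
$$\sum_js_j\ge\frac14\int_0^T\operatorname{tr}Q\,dt .$$

*Proof.* For $s\in\mathbb C$, let $\Psi''=(s^2-Q)\Psi$ with $\Psi(0)=I$ and $\Psi'(0)=sI$. Put
$$J(s)=\Psi'(T)+s\Psi(T),\qquad \alpha(s)=\det\frac{e^{-sT}J(s)}{2s}.$$
The function $\alpha$ is meromorphic, with a possible pole only at $0$.

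*Behaviour at infinity.* The matrix $M=e^{-st}\Psi$ satisfies
$$M(t)=I-\int_0^t\frac{1-e^{-2s(t-\tau)}}{2s}Q(\tau)M(\tau)\,d\tau,\qquad \frac{e^{-sT}J}{2s}=I-\frac1{2s}\int_0^TQM .$$
Hence $\alpha(s)=1-\frac1{2s}\int\operatorname{tr}Q+O(|s|^{-2})$ as $s\to\infty$, uniformly in $\operatorname{Re}s\ge0$.

*The imaginary axis.* For $s=ik$ with $k\ne0$ real, the Wronskian $\Psi^*\Psi'-\Psi'^*\Psi$ is constant and equals $2ikI$. Evaluating at $T$,
$$J^*J=(\Psi'-ik\Psi)^*(\Psi'-ik\Psi)+4k^2I .$$
Thus $|\alpha(ik)|\ge1$. In particular $1/\alpha$ is holomorphic near $0$.

*Zeros.* Let $\operatorname{Re}s>0$. A vector $v$ lies in $\ker J(s)$ exactly when $\psi=\Psi v$ extends to an $L^2$ solution on $\mathbb R$. So the zeros of $\alpha$ in this half-plane are the $s_j$.

At such a zero, take $0\ne v\in\ker J$. Since $\Psi(T)^*J$ is Hermitian, $\psi(T)$ is orthogonal to $\operatorname{ran}J$. Write a dot for $\partial_s$. Integrating $(\langle\psi,\dot\psi'\rangle-\langle\psi',\dot\psi\rangle)'=2s|\psi|^2$ gives
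$$\langle\psi(T),\dot Jv\rangle=|\psi(0)|^2+|\psi(T)|^2+2s\int_0^T|\psi|^2>0 .$$
Hence $\dot Jv\notin\operatorname{ran}J$. Expanding the determinant in a basis that starts with a basis of $\ker J$ shows that the zero has order $\dim\ker J$.

*Conclusion.* The function
$$f(s)=\frac1{\alpha(s)}\prod_j\frac{s-s_j}{s+s_j}$$
is holomorphic on the closed right half-plane. It tends to 1 at infinity, and $|f|\le1$ on the imaginary axis. By the maximum principle, $|f|\le1$ on the half-plane. As $s\to+\infty$,
$$f(s)=1+\frac1s\Big(\frac12\int\operatorname{tr}Q-2\sum_js_j\Big)+O(s^{-2}),$$
so the bracket is nonpositive. $\square$

## 3. The Neumann bounds in Theorems 2 and 3

Write $x=(t,y)\in\mathbb R\times\mathbb R^{d-1}$ and $\Omega_t=\{y:(t,y)\in\Omega\}$. After a translation, $\Omega\subset(0,T)\times(0,\ell)^{d-1}$ for some $T$ and all large $\ell$. Put
$$\mathcal E(\lambda)=\int_{\mathbb R^{d-1}}(\lambda-|\xi|^2)_+\frac{d\xi}{(2\pi)^{d-1}}=\frac{2\,\omega_{d-1}\,\lambda^{(d+1)/2}}{(d+1)(2\pi)^{d-1}} .$$
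The definition of $a_d$ and the identity $\int_{\mathbb R}(r-\tau^2)_+^{1/2}d\tau=\frac\pi2r_+$ give
$$\frac{|\Omega|\,\mathcal E(\lambda)}{\pi\sqrt\lambda}=a_dW(\lambda),\qquad \frac{|\Omega|\,\mathcal E(\lambda)}4=\frac{|\Omega|}{(2\pi)^d}\int(\lambda-|p|^2)_+^{1/2}dp. \tag{5}$$

Consider the $n$ frequencies $\xi\in\frac{2\pi}\ell\mathbb Z^{d-1}$ with $|\xi|^2<\lambda$. For $v\in\mathbb C^n$, put
$$u_v(y)=\ell^{-(d-1)/2}\sum_\xi v_\xi e^{i\xi\cdot y}.$$
By Parseval's identity on the cube, $\int_{\Omega_t}|u_v|^2\le|v|^2$. Define a bounded measurable Hermitian matrix function $Q$ by
$$\langle v,Q(t)v\rangle=\int_{\Omega_t}\big(\lambda|u_v|^2-|\nabla u_v|^2\big)\,dy .$$
Then $Q\le\lambda I$. Plane waves have constant modulus, so
$$\int_0^T\operatorname{tr}Q\,dt=|\Omega|\,\ell^{1-d}\sum_\xi(\lambda-|\xi|^2)\ \longrightarrow\ |\Omega|\,\mathcal E(\lambda)\qquad(\ell\to\infty). \tag{6}$$

For $\psi\in H^1((0,T);\mathbb C^n)$, the function $u(t,y)=u_{\psi(t)}(y)$ belongs to $H^1(\Omega)$. Applying the Parseval bound to $\psi'(t)$ and $\psi(t)$, we get for every $s\ge0$
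$$\int_\Omega\big(|\nabla u|^2-(\lambda-s^2)|u|^2\big)\le\int_0^T\big(|\psi'|^2+s^2|\psi|^2-\langle\psi,Q\psi\rangle\big)\,dt. \tag{7}$$
On any subspace where the right side is negative definite, the map $\psi\mapsto u$ is therefore injective. So $N_N(\lambda-s^2)$ is at least the index of the right side.

**Proof that $N_N\ge a_dW$.** By scaling, assume $\lambda=1$. Apply Lemma 6 to (7) with $s=0$. Then use (6) and (5). $\square$

**Proof of Theorem 2.** Let $s_j$ be as in Lemma 7. Extending the integral on the right of (7) to $\mathbb R$ only increases it. The extended form is negative definite on the span of the eigenfunctions with $s_j>s$. Thus $N_N(\lambda-s^2)\ge\#\{j:s_j>s\}$, and
$$\sum_j(\lambda-\mu_j)_+^{1/2}=\int_0^\infty N_N(\lambda-s^2)\,ds\ge\sum_js_j\ge\frac14\int_0^T\operatorname{tr}Q\,dt .$$
By (6) and (5), this proves (3) for $\gamma=\frac12$.

For $\gamma>\frac12$ we use the argument of Aizenman and Lieb [21]. There is $c_\gamma>0$ with
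$$r_+^\gamma=c_\gamma\int_0^\infty(r-\tau)_+^{1/2}\,\tau^{\gamma-3/2}\,d\tau\qquad(r\in\mathbb R).$$
Integrating the case $\gamma=\frac12$ at energy $\lambda-\tau$ against $c_\gamma\tau^{\gamma-3/2}d\tau$ gives (3).

Finally, the Neumann eigenvalues of $\Omega\times(0,L)$ are $\mu_j+(\pi l/L)^2$ with $l=0,1,\dots$. The number below $\lambda$ is
$$\sum_j\Big\lceil\frac L\pi(\lambda-\mu_j)_+^{1/2}\Big\rceil\ge\frac{L|\Omega|}{(2\pi)^{d+1}}\int_{\mathbb R^d}2(\lambda-|p|^2)_+^{1/2}dp=\frac{\omega_{d+1}L|\Omega|}{(2\pi)^{d+1}}\lambda^{(d+1)/2}.$$
This is Pólya's inequality for the cylinder. $\square$

## 4. The Dirichlet bounds in Theorems 3 and 4

Operators on $L^2(\mathbb R^{d-1})$ act on functions of $(t,y)$ in the variable $y$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

**Proposition 8.** Let $Y\ge0$ be a bounded operator on $L^2(\mathbb R^{d-1})$. Suppose that $\|Y^{1/2}1_G\|_2^2\le\rho|G|$ for every bounded measurable set $G$. Let $V\subset C_c^\infty(\Omega)$ be a finite-dimensional subspace such that
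$$\|\partial_tu\|^2<\|1_\Omega Yu\|^2\qquad(0\ne u\in V). \tag{8}$$
Then $\dim V\le\rho|\Omega|/\pi$.

*Proof.* Choose orthogonal projections $\Pi_n$ of rank $n$ that increase strongly to the identity. Put $R=\Pi_nY^{1/2}$, regarded as a map into $\mathbb C^n$. Then $R^*R\to Y$ strongly. Since $V$ is finite-dimensional, we can fix $n$ so that (8) holds with $R^*R$ in place of $Y$.

Let $\chi_t$ be multiplication by $1_{\Omega_t}$, and let $\varepsilon>0$. For $u\in V$ put
$$B(t)=R\chi_tR^*+\varepsilon I,\qquad\psi(t)=Ru(t,\cdot).$$
Then $\psi\in H_0^1((0,T);\mathbb C^n)$. Since $\partial_tu$ is supported in $\Omega$, we have $\psi'=R\chi_t\partial_tu$. Also $\|B^{-1/2}R\chi_t\|\le1$, because $R\chi_tR^*\le B$. Therefore
$$\langle\psi',B^{-1}\psi'\rangle\le\|\partial_tu(t,\cdot)\|^2,\qquad\langle\psi,B\psi\rangle\ge\|\chi_tR^*Ru(t,\cdot)\|^2 .$$

So the form in Lemma 5 is negative at $\psi$ whenever $u\neq0$. In particular $u\mapsto\psi$ is injective. Since $\operatorname{tr}B(t)=\|R\chi_t\|_2^2+\varepsilon n\le\rho|\Omega_t|+\varepsilon n$, Lemma 5 gives
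$$\pi\dim V\le\rho|\Omega|+\varepsilon nT .$$
Let $\varepsilon\to0$. $\square$

**Proof that $N_D\le A_dW$.** Let $V\subset C_c^\infty(\Omega)$ have dimension $N_D(\lambda)$, with $\|\nabla u\|^2<\lambda\|u\|^2$ for all nonzero $u\in V$. Let $H=-\Delta_y$ on $\mathbb R^{d-1}$. For $c>0$ put
$$Y=\frac{(\lambda+c^2-H)_+}{2c}.$$
Then $\lambda-H\le2cY-c^2$. For $0\ne u\in V$ we have $u=1_\Omega u$, so
$$\|\partial_tu\|^2<\langle u,(\lambda-H)u\rangle\le2c\langle u,Yu\rangle-c^2\|u\|^2=\|1_\Omega Yu\|^2-\|1_\Omega Yu-cu\|^2. \tag{9}$$
Thus (8) holds. By Plancherel's theorem we may take $\rho=\mathcal E(\lambda+c^2)/2c$. Proposition 8 gives
$$N_D(\lambda)\le\frac{|\Omega|\,\mathcal E(\lambda+c^2)}{2\pi c}.$$
For $c^2=\lambda/d$, the right side equals $A_dW(\lambda)$ by (5). $\square$

**The numerical bounds in Theorem 3.** The counting inequalities give
$$\lambda_k\ge A_d^{-2/d}w_k,\qquad\mu_{k+1}\le a_d^{-2/d}w_k .$$
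For $d\le5$ these factors are in the table. Log-convexity of the Gamma function gives
$$\sqrt{\frac d{2\pi}}\le\frac{\omega_{d-1}}{\omega_d}\le\sqrt{\frac{d+1}{2\pi}},\qquad\text{hence}\qquad A_d<\sqrt{\frac{2e}\pi}<1.32,\quad a_d^{-2}\le\frac{\pi(d+1)^2}{8d}.$$
For $d\ge6$ it follows that $A_d^{-2/d}>1.32^{-1/3}>0.9$. The bound for $a_d^{-2}$ is less than $1.22^6$ at $d=6$, and it grows by a factor less than $8/7$ at each later step. So $a_d^{-2/d}<1.22$ for all $d\ge6$. $\square$

**Proof of Theorem 4.** Choose the $t$-axis along the field. In a suitable gauge the operator is $-\partial_t^2+H$, where $H$ is the Landau Hamiltonian on $\mathbb R^2$. Its eigenvalues are $(2j+1)b$ for $j\ge0$. The kernel of each eigenprojection equals $b/2\pi$ on the diagonal.

Inequality (9) holds with this $H$. The function $E\mapsto(\Lambda-E)_+$ is convex, so its value at the midpoint of $[2jb,(2j+2)b]$ is at most its average there. Hence
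$$\frac b{2\pi}\sum_{j\ge0}\big(\Lambda-(2j+1)b\big)_+\le\frac1{4\pi}\int_0^\infty(\Lambda-E)_+\,dE=\mathcal E(\Lambda).$$
So the same $\rho$ is admissible, and $N_{D,b}\le A_3W$.

For cubes whose side tends to infinity, the standard density of states formula [22] reads
$$\frac{N_{D,b}(\lambda)}{|\Omega|}\longrightarrow\frac b{2\pi^2}\sum_{j\ge0}\big(\lambda-(2j+1)b\big)_+^{1/2}.$$
At $\lambda=3b/2$, this limit is $2/\sqrt3$ times the Weyl density $\lambda^{3/2}/6\pi^2$. This proves optimality. $\square$

## 5. High dimensions: proof of Theorem 1

In this section $C$ denotes absolute constants. By scaling $\Omega$ we may assume $\lambda=d$. We write $W=W(d)$ and set
$$h=\tfrac12d^{-1/12}.$$

### 5.1. Choice of two coordinates

Let $\mathcal F$ be the unitary Fourier transform. The operator $X=\mathcal F1_\Omega\mathcal F^*$ is an orthogonal projection with kernel $g(p-p')$, where
$$g(\eta)=(2\pi)^{-d}\int_\Omega e^{-i\eta\cdot x}dx,\qquad\int|g|^2=v:=(2\pi)^{-d}|\Omega| .$$
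For real $f\in L^2\cap L^\infty$, the operator $fXf$ is trace class, with trace $v\int f^2$.

The $d$ numbers $\int|g|^2\eta_j^2/|\eta|^2\,d\eta$ add up to $v$. Relabel the coordinates so that the first two numbers are the smallest. Write $\eta=(\eta',\eta'')$ and $p=(\zeta,\xi)$ in $\mathbb R^2\times\mathbb R^{d-2}$. By the Cauchy–Schwarz inequality,
$$\int|g(\eta)|^2\frac{|\eta'|}{|\eta|}\,d\eta\le v\sqrt{2/d}. \tag{10}$$

For real $\tau$, put
$$I(\tau)=\int_{\mathbb R^{d-2}}(d+\tau-|\xi|^2)_+\,d\xi=\frac{2\omega_{d-2}}d(d+\tau)_+^{d/2}.$$
Since $\omega_d=2\pi\omega_{d-2}/d$, we have
$$\pi vI(0)=W,\qquad I(\tau)\le e^{\tau/2}I(0),\qquad|\{\xi:|\xi|^2<d\}|=\tfrac12I(0). \tag{11}$$
For $\tau\le2$ we also have
$$\int(d+\tau-|\xi|^2)_+^2\,d\xi=\frac{4(d+\tau)_+}{d+2}I(\tau)\le4I(\tau). \tag{12}$$

### 5.2. Decoupling

Divide the $\zeta$-plane into the squares $\square$ of the grid $h\mathbb Z^2$. Let $\zeta_\square$ be the corner of $\square$ nearest to the origin. For $\zeta\in\square$, put $\bar\zeta=\zeta_\square$ and $\delta=\zeta-\bar\zeta$. Then
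$$|\delta|^2\le2h^2,\qquad|\bar\zeta|^2\le|\zeta|^2\le(1+h)(|\bar\zeta|^2+2h). \tag{13}$$
Let $P_\square$ be multiplication by $1_\square(\zeta)$, and let $R$ be multiplication by $|\bar\zeta|^2+h^2$. For a bounded operator $K$ on $L^2(\mathbb R^d)$, put
$$K_\square=P_\square KP_\square,\qquad K^\circ=\sum_\square K_\square .$$

Let $n_+(S)$ be the largest dimension of a space of compactly supported $L^2$ functions on which the form of $S$ is positive definite. Then $n_+(S_1+S_2)\le n_+(S_1)+n_+(S_2)$.

For compact self-adjoint $S$ and $\tau\ge0$, let $n(\tau,S)$ be the number of eigenvalues greater than $\tau$. For $c>0$,
$$\int_{\mathbb R^2}n(\tau+c|\zeta|^2,S)\,d\zeta=\frac\pi c\operatorname{tr}(S-\tau)_+. \tag{14}$$
This identity turns a count into a trace, which is why we single out exactly two coordinates.

**Lemma 9.** Let $K$ be bounded and self-adjoint, with kernel $g(p-p')k(p,p')$. Suppose that
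$$|k(p,p')|\le(1+|\xi-\xi'|^2)\Big(d+2-\frac{|\xi|^2+|\xi'|^2}2\Big)_+. \tag{15}$$
Then $n_+\big(\pm(K-K^\circ)-hR\big)\le ChW$.

*Proof.* Fix $\eta=p-p'$ and put $m=(\xi+\xi')/2$. Then $(|\xi|^2+|\xi'|^2)/2=|m|^2+|\eta''|^2/4$. By (11) and (12),
$$\int|k|^2\,dm\le4(1+|\eta''|^2)^2\,I\big(2-|\eta''|^2/4\big)\le CI(0)\,e^{-|\eta''|^2/16}.$$

The set of $\zeta'\in\square$ with $\zeta'+\eta'\notin\square$ has area at most $2h^2\min(1,|\eta'|/h)$. Moreover,
$$\min(1,|\eta'|/h)\,e^{-|\eta''|^2/16}\le\frac Ch\,\frac{|\eta'|}{|\eta|}.$$
Indeed, if $|\eta'|\ge|\eta''|$, the left side is at most $1\le\sqrt2|\eta'|/|\eta|$. Otherwise the exponential is at most $e^{-|\eta|^2/32}\le C/|\eta|$.

Integrating against $|g(\eta)|^2$ and using (10), we obtain for every square
$$\|(1-P_\square)KP_\square\|_2^2\le Ch\,d^{-1/2}W .$$

Let $R_\square$ be the value of $R$ on $\square$. Then $\sum_\square R_\square^{-2}\le Ch^{-4}$. By self-adjointness and the inequality $2(R_\square R_{\square'})^{-1}\le R_\square^{-2}+R_{\square'}^{-2}$,
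$$\|R^{-1/2}(K-K^\circ)R^{-1/2}\|_2^2\le\sum_\square R_\square^{-2}\|(1-P_\square)KP_\square\|_2^2\le Ch^{-3}d^{-1/2}W .$$
So this operator has at most $Ch^{-5}d^{-1/2}W$ eigenvalues of modulus greater than $h$. Since $d^{-1/2}=(2h)^6$, the lemma follows. $\square$

### 5.3. The Dirichlet inequality

Put
$$\beta(\xi)=(d+2h-|\xi|^2)_+,\qquad r(\zeta)=|\zeta|^2+2h,\qquad K=\beta^{1/2}X\beta^{1/2}.$$
We first show that
$$N_D(d)\le n_+(K-r). \tag{16}$$

Let $V\subset C_c^\infty(\Omega)$ have dimension $N_D(d)$, with $\|\nabla u\|^2<d\|u\|^2$ for all nonzero $u\in V$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $0\ne u\in V\otimes\mathbb C^2$, put
$$f=\big(-i\sigma_1\partial_1-i\sigma_2\partial_2+\sqrt{2h}\,\sigma_3\big)u .$$
Then $f$ is supported in $\Omega$, so $X\hat f=\hat f$. Also $|\hat f|^2=r|\hat u|^2$. Since $\beta-r\ge d-|p|^2$,
$$\int\frac\beta r|\hat f|^2=\int\beta|\hat u|^2>\int r|\hat u|^2=\|f\|^2 .$$

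The operator $S=(\beta/r)^{1/2}X$ is compact. We have shown that $S^*S\otimes I_2$ has at least $2\dim V$ eigenvalues greater than 1. Hence $SS^*=r^{-1/2}Kr^{-1/2}$ has at least $\dim V$ such eigenvalues. Approximating its eigenvectors by compactly supported functions gives (16).

The kernel of $K$ satisfies (15), by the arithmetic–geometric mean inequality. Also $r-hR\ge(1-h)(|\bar\zeta|^2+2h)$. So (16) and Lemma 9 give
$$N_D(d)\le\sum_\square n\big((1-h)(|\zeta_\square|^2+2h),K_\square\big)+ChW .$$

All the blocks $K_\square$ are unitarily equivalent, by translation in $\zeta$. They are nonnegative and have trace $vh^2I(2h)$. Let $K_0$ be one of them. By (13), (14) and (11), the sum is at most
$$\frac1{h^2}\int_{\mathbb R^2}n\Big(\frac{1-h}{1+h}|\zeta|^2,K_0\Big)d\zeta=\frac{1+h}{1-h}\,\pi vI(2h)\le\frac{1+h}{1-h}\,e^hW .$$
Thus $N_D(d)\le(1+Ch)W$.

### 5.4. The Neumann inequality

Write $N=N_N(d)$. We may assume $N\le W$, since otherwise there is nothing to prove. Let $\Pi$ be multiplication by $1_{\{|\xi|^2<d\}}$, and now put
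$$K=\Pi\Big(d\,X-\sum_{j=1}^{d-2}\xi_jX\xi_j-(1+h^{-1})\sum_{i=1}^2\delta_iX\delta_i\Big)\Pi .$$

For compactly supported $\varphi\in L^2(\mathbb R^d)$, let $u$ be the restriction of $\mathcal F^*\Pi\varphi$ to $\Omega$. Then $u\in H^1(\Omega)$. Since $\zeta=\bar\zeta+\delta$ and $\|X\|\le1$, we have for $i=1,2$
$$\int_\Omega|\partial_iu|^2=\|X\zeta_i\Pi\varphi\|^2\le(1+h)\|\bar\zeta_i\varphi\|^2+(1+h^{-1})\|X\delta_i\Pi\varphi\|^2 .$$
Consequently
$$\int_\Omega\big(d\,|u|^2-|\nabla u|^2\big)\ge\big\langle\varphi,(K-(1+h)|\bar\zeta|^2)\varphi\big\rangle ,$$
and so
$$N\ge n_+\big(K-(1+h)|\bar\zeta|^2\big). \tag{17}$$

We check the hypothesis of Lemma 9. The function $k$ vanishes unless $|\xi|^2<d$ and $|\xi'|^2<d$. There it equals
$$\Big(d-\frac{|\xi|^2+|\xi'|^2}2\Big)+\frac{|\xi-\xi'|^2}2-(1+h^{-1})\,\delta\cdot\delta' .$$
The last term has modulus at most $3h\le2$, so (15) holds. Lemma 9 and (17) give
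$$N\ge\sum_\square n\big(h^3+(1+2h)|\zeta_\square|^2,K_\square\big)-ChW. \tag{18}$$

Blocks in the same quadrant of the $\zeta$-plane are unitarily equivalent, because translation between them preserves $\delta$. Let $K_1,\dots,K_4$ be the blocks of the four squares that touch the origin. On these squares $\bar\zeta=0$, so (17) gives $n(0,K_i)\le N\le W$. Each $K_i$ is trace class, and by (11)
$$\operatorname{tr}K_i\ge vh^2\Big(I(0)-3h\cdot\frac{I(0)}2\Big)\ge\frac{h^2}\pi(1-2h)W .$$
It follows that
$$\operatorname{tr}(K_i-h^3)_+\ge\operatorname{tr}K_i-h^3\,n(0,K_i)\ge\frac{h^2}\pi(1-2h-\pi h)W .$$

Now use $|\bar\zeta|\le|\zeta|$ and apply (14) in each quadrant. The sum in (18) is at least
$$\sum_{i=1}^4\frac{\pi}{4h^2(1+2h)}\operatorname{tr}(K_i-h^3)_+\ge\frac{1-2h-\pi h}{1+2h}\,W .$$
Thus $N\ge(1-Ch)W$. This completes the proof of Theorem 1. $\square$
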